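\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\Reff}{R_{\mathrm{eff}}}
\newcommand{\eps}{\varepsilon}

\title{Decay of correlations and failure of the Alexander--Orbach conjecture in spread-out oriented percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sufficiently spread-out oriented percolation on $\Z^d\times\Z_+$ has mean-field critical exponents for $d>4$, but the Alexander--Orbach conjecture for the random walk on its incipient infinite cluster has been proved only for $d>6$. We show that the conjecture is false for $d=5$. The expected resistance from the origin to level $n$ is $O(n^{1-\alpha})$ with $\alpha>0$, and the lower spectral dimension is strictly larger than $4/3$. For $d=6$ the resistance is $O(n(\log n)^{-\alpha})$, and the return probability is of smaller order than $t^{-2/3}$. On the way, we prove a pointwise local limit theorem, with a Gaussian error bound, for the critical two-point function in every dimension $d>4$. Its proof is a space-time version of Hara's method for the $x$-space decay of critical correlations.
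\end{abstract}

\noindent{\small\emph{AMS subject classifications.} 60K35, 82B43, 60K37, 82B41.\\
\emph{Key words.} Oriented percolation, two-point function, lace expansion, incipient infinite cluster, effective resistance, spectral dimension.}

\section{Introduction}

\subsection{The model and results}

The subject of this paper is critical oriented percolation on $\Z^d\times\Z_+$ above its upper critical dimension $4$. We show that its two-point function is pointwise asymptotic to a heat kernel. We use this to prove that, for $d=5$, the simple random walk $X$ on the incipient infinite cluster obeys
\begin{equation}
P(X_{2t}=X_0)\le t^{-2/3-\eps}\qquad\text{for all large }t,
\end{equation}
with some $\eps>0$. The conjecture of Alexander and Orbach \cite{AO} predicts the exponent $2/3$.

Here are the definitions. Fix an integer $L\ge1$, and let $D$ be the uniform probability distribution on $\Omega=\{x\in\Z^d:\|x\|_\infty\le L\}$. A \emph{point} is an element $u=(x_u,t_u)$ of $\Z^d\times\Z_+$. We call $t_u$ its \emph{time}, and put $o=(0,0)$. A \emph{bond} is a pair $(u,v)$ with $t_v=t_u+1$ whose \emph{step} $x_v-x_u$ lies in $\Omega$. Bonds are independently \emph{occupied} with probability $p/|\Omega|$. Paths always follow the orientation of the bonds. We write $u\to v$ if $u=v$ or if there is an occupied path from $u$ to $v$. Throughout, $p$ is the critical value $p_c$ for the existence of infinite occupied paths. The \emph{two-point function} is
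\begin{equation}
\tau(u,v)=\PP(u\to v),\qquad \tau_n(x)=\tau(o,(x,n)).
\end{equation}

Let $N_n$ be the number of $x$ with $o\to(x,n)$. For $d>4$ and large $L$, the limit
\begin{equation}\label{e:iic}
\PP_\infty(E)=\lim_{n\to\infty}\frac{\E[N_n;E]}{\E[N_n]}
\end{equation}
exists for cylinder events $E$ and defines a probability measure \cite{HHS02}. The \emph{incipient infinite cluster} (IIC) is the graph formed under $\PP_\infty$ by the occupied bonds $(u,v)$ with $o\to u$. We regard it as an \emph{unoriented} graph with unit resistances. Let $\Reff(n)$ be the effective resistance between $o$ and the set of points of the IIC with time $n$. Let $X$ be the simple random walk on the IIC started at $o$, with law $P$ and expectation $E$ given the cluster. Let $T_n$ be the number of steps that $X$ takes to reach a point with time $n$.

Our results are the following.

\begin{theorem}\label{t:llt}
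Let $d\ge5$ and let $L$ be sufficiently large. There are positive constants $A=1+O(L^{-d})$, $\sigma^2\approx L^2$ and $\delta$ such that, for all $n\ge1$ and $x\in\Z^d$,
\begin{equation}\label{e:llt}
\Bigl|\tau_n(x)-\frac{A}{(2\pi\sigma^2n)^{d/2}}e^{-|x|^2/(2\sigma^2n)}\Bigr|
\le \frac{C_L}{n^{d/2+\delta}}\,e^{-c_L|x|^2/n}.
\end{equation}
\end{theorem}

\begin{theorem}\label{t:res}
Let $d\in\{5,6\}$ and let $L$ be sufficiently large. There is $\alpha\in(0,1)$ such that, for all $n\ge2$,
\begin{equation}\label{e:res}
\E_\infty[\Reff(n)]\le C_L\Psi(n),\qquad
\Psi(n):=\begin{cases}n^{1-\alpha}&(d=5),\\ n(\log n)^{-\alpha}&(d=6).\end{cases}
\end{equation}
\end{theorem}

\begin{cor}\label{c:rw}
Let $L$ and $\alpha$ be as in Theorem \ref{t:res}.

\textup{(i)} If $d=5$, then $\PP_\infty$-almost surely
\begin{equation}\label{e:ds}
\liminf_{t\to\infty}\frac{-2\log P(X_{2t}=o)}{\log t}\ge\frac4{3-\alpha}>\frac43,
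\qquad
\limsup_{n\to\infty}\frac{\log E[T_n]}{\log n}\le3-\alpha .
\end{equation}

\textup{(ii)} If $d=6$, the random variables $t^{2/3}(\log t)^{2\alpha/3}P(X_{2t}=o)$, $t\ge2$, are tight under $\PP_\infty$.
\end{cor}

\begin{remark}
(i) For $d>6$, Barlow, J\'arai, Kumagai and Slade \cite{BJKS} proved that $\E_\infty[\Reff(n)]$ is of order $n$, that $P(X_{2t}=o)$ is of order $t^{-2/3}$ in probability, and that the two limits in \eqref{e:ds} are $4/3$ and $3$. They left $d=5,6$ open. Our results show that the condition $d>6$ is sharp, although the percolation exponents are mean-field for all $d>4$.

(ii) Our $\alpha$ is not explicit and may depend on $L$. We prove no matching lower bound, and we do not show that the first quotient in \eqref{e:ds} converges. For $d=6$, the corollary excludes the mean-field order of the return probability, but it is compatible with spectral dimension $4/3$.

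(iii) Summing \eqref{e:llt} over $n$ gives the oriented counterpart of the main theorem of \cite{Hara}:
\[
\sum_n\tau_n(x)=\frac{A\,\Gamma(d/2-1)}{2\pi^{d/2}\sigma^2}\,|x|^{2-d}\bigl(1+o(1)\bigr)\qquad(|x|\to\infty).
\]
\end{remark}

Gaussian behavior of the Fourier transform of $\tau_n$ was proved by Nguyen and Yang \cite{NY95} and by van der Hofstad and Slade \cite{HS03}. The inductive method of \cite{HS02,HS03} also gives the order of $\sup_x\tau_n(x)$, and a local limit theorem for averages over boxes of diverging size. Its hypotheses cannot give a pointwise statement, because they hold also for self-avoiding walk, whose $n$-step two-point function vanishes at $x=0$.

We follow the strategy that Hara \cite{Hara} devised for unoriented models (see \cite{LS} for a later simplification). Convergence of the lace expansion is borrowed from earlier work. A pointwise bound on the expansion kernel is then obtained by extracting long lines from its diagrams. Finally, a Gaussian lemma for kernels of either sign converts this bound into pointwise asymptotics. Here the Gaussian lemma has to resolve time as well as space.

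The closest precedents for Theorem \ref{t:res} concern the trace of a critical branching random walk. For that model, the first line of \eqref{e:res} is due to J\'arai and Nachmias \cite{JN}, and the second to J\'arai and Mata L\'opez \cite{JM}. We take from \cite{JN} the mechanism that lowers the resistance: two side branches of the backbone collide and form a macroscopic loop, and this happens on every scale. For unoriented percolation in high dimensions the conjecture is true, by Kozma and Nachmias \cite{KN}.

The proofs in \cite{JN,JM} use the exact decomposition of a conditioned tree into independent pieces. A conditioned percolation cluster has no such decomposition. The usual inequalities lose a constant factor, and that loss would cancel the gain from a loop. We avoid it by comparing two consecutive scales under the \emph{same} conditioned measure. Inequalities that lose constants are then needed only for error terms and for the cost of the detour, which is of second order in the current sent through it.

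\begin{notation}
Positive constants $C,c$ depend only on $d$, while $C_L,c_L$ may also depend on $L$. Their values may vary between occurrences. We write $f\approx g$ for $cg\le f\le Cg$, and put $\beta=L^{-d}$. The indicator of an event is $I[\cdot]$. For functions on $\Z^d$, $*$ is convolution, $\|\cdot\|_q$ is the $\ell^q$ norm, and $\hat f(k)=\sum_xf(x)e^{-ik\cdot x}$ for $k\in[-\pi,\pi]^d$. A function is \emph{symmetric} if it is invariant under permutations and sign changes of the coordinates. The \emph{distance} between points $u,v$ is $|x_u-x_v|$. The \emph{slab} $[a,b]$ consists of the bonds between times $a$ and $b$.

We fix a total order on $\Omega$. If $u\to v$, the \emph{first path} from $u$ to $v$ is the occupied path from $u$ to $v$ whose sequence of steps is lexicographically smallest.
\end{notation}

\subsection{Framework of the proof}

We now reduce the two theorems to four statements, which are proved in Sections \ref{s:gauss}--\ref{s:step}. Corollary \ref{c:rw} is derived in Appendix \ref{a:rw}.

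\subsubsection{Results from earlier work}

Apart from the existence of the limit \eqref{e:iic}, we use the following facts about the critical model.

\begin{prop}\label{p:known}
Let $d\ge5$ and let $L$ be sufficiently large. For all $n\ge1$ and $\eps>0$,
\begin{gather}
1\le\|\tau_n\|_1\le C,\qquad \|\tau_n\|_\infty\le C\beta n^{-d/2},\qquad \sum_x|x|^2\tau_n(x)\le CL^2n,\label{e:k1}\\
\sum_x|x|^4\tau_n(x)\le C_Ln^2,\label{e:k2}\\
\PP(N_n>0)\le C_L/n,\label{e:k3}\\
\PP_\infty(|B_n|<\eps n^2)\le C_L\eps^{c_L},\label{e:k4}
\end{gather}
where $B_n=\{u:o\to u,\ t_u<n\}$.
\end{prop}

The bounds \eqref{e:k1} are from \cite{HS02,HS03}. (The lower bound holds because $\|\tau_n\|_1$ is submultiplicative and has a positive limit.) For \eqref{e:k2} see \cite{CS,SS}, and for \eqref{e:k3} see \cite{HHS07}. The bound \eqref{e:k4} is a weak form of the volume estimate of \cite[Section 3]{BJKS}, which is proved there for all $d>4$. It is used only for Corollary \ref{c:rw}.

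\subsubsection{A space-time Gaussian lemma}

Given real symmetric functions $J_m$, $m\ge1$, not necessarily positive, define
\begin{equation}\label{e:ren}
G_0(x)=I[x=0],\qquad G_n=\sum_{m=1}^nJ_m*G_{n-m},\qquad F(z,k)=1-\sum_{m\ge1}\hat J_m(k)z^m .
\end{equation}

\begin{theorem}\label{t:gauss}
Let $d\ge5$. Suppose that, with positive constants $K_0,K_1$ and for all $m,n\ge1$,
\begin{gather}
F(1,0)=0,\qquad |F(z,k)|\ge K_0(|1-z|+|k|^2)\quad(|z|\le1,\ k\in[-\pi,\pi]^d),\label{e:g1}\\
\sum_x|x|^r|J_m(x)|\le K_1m^{(r-d)/2}\quad(r=0,4),\label{e:g2}\\
\|J_m\|_\infty\le K_1m^{-d},\label{e:g3}\\
\|G_n\|_1\le K_1,\qquad \|G_n\|_\infty\le K_1n^{-d/2}.\label{e:g4}
\end{gather}
Suppose also that
\begin{equation}\label{e:A}
A:=\Bigl(\sum_{m,x}mJ_m(x)\Bigr)^{-1}\quad\text{and}\quad \sigma^2:=\frac Ad\sum_{m,x}|x|^2J_m(x)
\end{equation}
are positive. Then, with some $\delta'=\delta'(d)>0$ and uniformly in $x$,
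\begin{equation}\label{e:gconc}
G_n(x)=A(2\pi\sigma^2n)^{-d/2}e^{-|x|^2/(2\sigma^2n)}+O(n^{-d/2-\delta'}).
\end{equation}
\end{theorem}

The pointwise hypothesis \eqref{e:g3} is the one that distinguishes oriented percolation from self-avoiding walk.

\subsubsection{Reduction of Theorem \ref{t:llt} to two lemmas}

The first lemma supplies the kernel, together with its pointwise bound.

\begin{lemma}\label{l:pi}
Let $d\ge5$ and let $L$ be sufficiently large. Then $G_n=\tau_n$ obeys \eqref{e:ren} with $J_1=p_cD$ and $J_m=\Pi_m$ for $m\ge2$, where the $\Pi_m$ are symmetric and
\begin{equation}\label{e:pi}
\begin{aligned}
\|\Pi_m\|_1&\le C\beta m^{-d/2},&\qquad \sum_x|x|^2|\Pi_m(x)|&\le C\beta L^2m^{1-d/2},\\
\|\Pi_m\|_\infty&\le C\beta^2m^{-d},& \sum_x|x|^4|\Pi_m(x)|&\le C_Lm^{2-d/2}.
\end{aligned}
\end{equation}
\end{lemma}

The second lemma controls large displacements. Let $\tau_n^{>r}(x)$ be the probability that some occupied path from $o$ to $(x,n)$ visits a point at distance more than $r$ from $o$.

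\begin{lemma}\label{l:tail}
Let $d\ge5$ and let $L$ be sufficiently large. For $n\ge1$, $r\ge0$ and $\lambda\ge2L\sqrt d$,
\begin{gather}
\|\tau_n^{>r}\|_1\le C_Le^{-c_Lr/\sqrt n},\label{e:t1}\\
\tau_n(x)\le C_Ln^{-d/2}e^{-c_L|x|^2/n},\label{e:t2}\\
\PP\bigl(o\to(x,t)\text{ for some }t\le n\text{ and }|x|>\lambda\sqrt n\bigr)\le C_Ln^{-1}e^{-c_L\lambda^2}.\label{e:t3}
\end{gather}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{t:llt}, assuming Theorem \ref{t:gauss} and Lemmas \ref{l:pi}, \ref{l:tail}]
Hypotheses \eqref{e:g2}--\eqref{e:g4} follow from \eqref{e:k1} and \eqref{e:pi}. For $0<z<1$ we have $F(z,0)\sum_n\|\tau_n\|_1z^n=1$, and the series diverges as $z\uparrow1$. Hence $F(1,0)=0$. With \eqref{e:pi}, this gives $p_c=1+O(\beta)$, $A=1+O(\beta)$ and $\sigma^2\approx L^2$.

Put $a(k)=\min\{L^2|k|^2,1\}$. Since $\hat D$ is a product of normalized Dirichlet kernels, $1-|\hat D(k)|\ge ca(k)$ and $1-\hat D(k)\le Ca(k)$. Therefore $|1-z\hat D(k)|\ge c(|1-z|+a(k))$ for $|z|\le1$. Moreover,
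\[
F(z,k)=p_c\bigl(1-z\hat D(k)\bigr)+\sum_{m\ge2}\sum_x\Pi_m(x)\bigl(1-z^m\cos k\cdot x\bigr),
\]
and the double sum is at most $C\beta(|1-z|+a(k))$ in absolute value. So \eqref{e:g1} holds for large $L$.

The left side of \eqref{e:llt} is now at most $C_Ln^{-d/2-\delta'}$ by \eqref{e:gconc}, and at most $C_Ln^{-d/2}e^{-c_L|x|^2/n}$ by \eqref{e:t2}. The geometric mean of these bounds is \eqref{e:llt}.
\end{proof}

We record a by-product. With $b_i=\sum_{m>i}\hat J_m(0)$, we have $F(z,0)=(1-z)\sum_ib_iz^i$, and so $\sum_{i\le n}b_i\|\tau_{n-i}\|_1=1$. Here $b_0=1$ and $\sum_{i\ge1}|b_i|\le C\beta$. Thus, for large $L$,
\begin{equation}\label{e:kappa}
1\le\|\tau_n\|_1\le\kappa:=1.01\qquad(n\ge0).
\end{equation}

\subsubsection{Reduction of Theorem \ref{t:res} to an estimate on one scale}

Let $\cC(u,t)$ be the graph of occupied bonds $(w,w')$ with $u\to w$ and $t_{w'}\le t$. If $u\to v$, let $\phi_{uv}$ be the unit current flow from $u$ to $v$ in the unoriented graph $\cC(u,t_v)$, and let $R(u,v)=\|\phi_{uv}\|^2$ be its energy. By Thomson's principle, $R(u,v)$ is the least energy of a unit flow from $u$ to $v$ in that graph. If $u\not\to v$, put $R(u,v)=t_v-t_u$.

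Then $R(u,v)\le t_v-t_u$, and $R(u,v)$ is a decreasing function of the configuration in the slab $[t_u,t_v]$. Flows in non-overlapping slabs are orthogonal, so
\begin{equation}\label{e:series}
R(u,v)\le R(u,w)+R(w,v)\qquad\text{if }u\to w\to v.
\end{equation}
For $j=1,2$, define
\[
\mu_j(k)=\sum_x\E\bigl[R(o,(x,k))^j;\ o\to(x,k)\bigr].
\]

Let $\Q_n$ be the probability measure on pairs $(\omega,x)$, with $\omega$ a bond configuration, given by
\[
\Q_n(d\omega,x)=\|\tau_n\|_1^{-1}\,I[o\to(x,n)]\,\PP(d\omega).
\]
We write $\Q_n[\cdot]$ for its expectation. The \emph{backbone} $\xi=(\xi(t))_{0\le t\le n}$ is the first path from $o$ to $(x,n)$. When $m$ divides $n$, put
\[
S_m=\sum_{0\le j<n/m}R\bigl(\xi(jm),\xi((j+1)m)\bigr).
\]
We call a pair $(m,\varrho)$ \emph{admissible} if
\begin{align}
\Q_n[S_m]&\le\varrho n&&\text{for every multiple $n$ of $m$},\label{e:ad1}\\
\mu_2(k)&\le(3\varrho m)^2&&\text{for every $k\le m$}.\label{e:ad2}
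\end{align}
Thus $\varrho$ bounds the resistance per unit length on scale $m$. Set $\ell(m)=1$ for $d=5$, and $\ell(m)=\log m$ for $d=6$.

\begin{prop}\label{p:step}
Let $d\in\{5,6\}$ and let $L$ be sufficiently large. There are integers $K,m_0\ge3$ and a number $\eta\in(0,0.03]$, depending only on $d$ and $L$, with the following property. If $m\ge m_0$ and $(m,\varrho)$ is admissible, then so is $\bigl(5Km,(1-\eta/\ell(m))\varrho\bigr)$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{t:res}, assuming Proposition \ref{p:step}]
The pair $(m_0,1)$ is admissible. Hence so is $(m_i,\varrho_i)$, where $m_i=(5K)^im_0$ and $\varrho_i=\prod_{j<i}(1-\eta/\ell(m_j))$. For $d=5$, $\varrho_i=(1-\eta)^i$. For $d=6$, we have $\log m_j\le C_L(j+1)$ and so $\varrho_i\le(i+1)^{-c_L}$. Applying \eqref{e:ad2} with the least $i$ such that $m_i\ge n$, we find $\alpha\in(0,1)$ with
\begin{equation}\label{e:mu2}
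\mu_2(k)^{1/2}\le C_L\Psi(n)\qquad(k\le n,\ n\ge2).
\end{equation}

Let $f\ge0$ be a function of $\cC(o,n)$. For $n'\ge n$, independence of slabs and \eqref{e:kappa} give $\E[N_{n'}f]\le\kappa\E[N_nf]$. By \eqref{e:iic},
\begin{equation}\label{e:dom}
\E_\infty[f]\le\kappa\,\E[N_nf].
\end{equation}
Finally, $\Reff(n)\le R(o,(x,n))$ whenever $o\to(x,n)$. So $\E_\infty[\Reff(n)]\le\kappa\mu_1(n)\le\kappa^{3/2}\mu_2(n)^{1/2}$.
\end{proof}

\section{Proof of the Gaussian lemma, Theorem \ref{t:gauss}}\label{s:gauss}

We first prove an $\ell^2$ form of \eqref{e:gconc}. We then use \eqref{e:g3} to show that $G_n$ varies slowly, which turns the $\ell^2$ estimate into a pointwise one. In this section, constants may depend on $K_0,K_1,A,\sigma$. Differentiating $\sum_n\hat G_n(k)z^n=1/F(z,k)$ in $z$ gives the standard identity
\begin{equation}\label{e:id}
nG_n=\sum_{a+m+b=n}m\,G_a*J_m*G_b\qquad(a,b\ge0,\ m\ge1).
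\end{equation}
Note that $\sum_mm\|J_m\|_1<\infty$ by \eqref{e:g2}.

\subsection{Estimates on $\hat G_n(k)$}

By H\"older's inequality, \eqref{e:g2} holds for all $r\in[0,4]$. Hence $\sum_{m,x}(m+|x|^2)^{5/4}|J_m(x)|<\infty$. Put $\zeta=|1-z|+|k|^2$. Taylor expansion of $1-z^m\cos k\cdot x$ and symmetry give, for $|z|\le1$,
\[
F=A^{-1}\bigl(1-z+\tfrac12\sigma^2|k|^2\bigr)+O(\zeta^{5/4}),\qquad \partial_zF=-A^{-1}+O(\zeta^{1/4}).
\]
The function $F_0=A^{-1}(1-ze^{-\sigma^2|k|^2/2})$ has the same expansions, and $|F_0|\ge c\zeta$. With \eqref{e:g1}, we get
\[
|\partial_z(1/F-1/F_0)|\le C\zeta^{-7/4},\qquad|\partial_z(1/F)|\le C\zeta^{-2}.
\]
On the circle $|z|=n/(n+1)$ we have $|1-z|\ge c(n^{-1}+|\arg z|)$. Cauchy's formula on this circle yields
\begin{equation}\label{e:f1}
|\hat G_n(k)-Ae^{-n\sigma^2|k|^2/2}|\le Cn^{-1/4},\qquad|\hat G_n(k)|\le\frac{C}{n|k|^2}.
\end{equation}

The second bound can be improved by iteration. Suppose that, for some $r\ge3/4$,
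\begin{equation}\label{e:f2}
|\hat G_n(k)|\le C(1+n|k|^2)^{-r}\qquad\text{for all }n,k.
\end{equation}
This is true for $r=3/4$, by \eqref{e:f1} and \eqref{e:g4}. Let $y=n|k|^2\ge1$, and note that $y\le Cn$. Then $\sum_{a\le n}|\hat G_a(k)|\le Cny^{-3/4}$. In the Fourier transform of \eqref{e:id}, the terms with $a\ge n/3$ or $b\ge n/3$ contribute at most $Cny^{-r-3/4}$. The terms with $m\ge n/3$ contribute at most
\[
Cn^{1-d/2}(ny^{-3/4})^2\le Cny^{-(d-1)/2}.
\]
So \eqref{e:f2} holds with $r$ replaced by $\min\{r+3/4,(d-1)/2\}$. After finitely many steps it holds with $r=(d-1)/2$.

Define $f_n$ on $\Z^d$ by $\hat f_n(k)=\hat G_n(k)-Ae^{-n\sigma^2|k|^2/2}$. Up to $O(e^{-cn})$, it is the error in \eqref{e:gconc}. Since $\frac34(d-1)>\frac d2$, Parseval's identity gives
\begin{equation}\label{e:l2}
\|f_n\|_2^2\le C\sup_k|\hat f_n(k)|^{1/2}\int|\hat f_n(k)|^{3/2}\,d^dk\le Cn^{-d/2-1/8}.
\end{equation}

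\subsection{From $\ell^2$ to pointwise bounds: Proof of \eqref{e:gconc}}

Let $n^{-1/2}\le\eps\le1/4$. Divide \eqref{e:id} by $n$ and write $G_n=G'+G''$, where $G'$ collects the terms with $a,b\ge\eps n$. By \eqref{e:f2}, $|\hat G'(k)|\le C(1+\eps n|k|^2)^{-(d-1)}$. Fourier inversion then gives
\[
|G'(x)-G'(x')|\le C|x-x'|(\eps n)^{-(d+1)/2}.
\]

Now consider $G''$. For each $m\le n/2$ there are at most $C\eps n$ terms, and in each of them $\max\{a,b\}\ge n/4$. By \eqref{e:g4}, these terms contribute at most $C\eps n^{-d/2}$ to $\|G''\|_\infty$. There are at most $n^2$ terms with $m>n/2$, and by \eqref{e:g3} each is at most $Cn^{-d}$. As $n^{2-d}\le\eps n^{-d/2}$, we obtain $\|G''\|_\infty\le C\eps n^{-d/2}$.

The Gaussian part of $f_n$ has Lipschitz constant $O(n^{-(d+1)/2})$. Hence
\[
|f_n(x)-f_n(x')|\le C\eps n^{-d/2}\qquad\text{if }|x-x'|\le\eps^{(d+3)/2}\sqrt n.
\]
Average over these $x'$, and use the Schwarz inequality and \eqref{e:l2}. The result is
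\[
n^{d/2}|f_n(x)|\le C\eps+C\eps^{-d(d+3)/4}n^{-1/16}.
\]
Taking $\eps=n^{-\delta'}$ with $\delta'=1/(16+4d(d+3))$ proves \eqref{e:gconc}. \qed

\section{Diagrammatic estimates}\label{s:diag}

\subsection{Rules for bounding diagrams}\label{s:rules}

Events in non-overlapping slabs are independent. In particular $\tau_{a+b}\le\tau_a*\tau_b$. For increasing events $\mathcal A,\mathcal B$, let $\mathcal A\circ\mathcal B$ be the event that they occur on disjoint sets of bonds. The BK inequality \cite{BK} states that $\PP(\mathcal A\circ\mathcal B)\le\PP(\mathcal A)\PP(\mathcal B)$. We also need a version with a weight, which is proved in Appendix \ref{a:bk}:
\begin{equation}\label{e:bk}
\E[f;\mathcal A\circ\mathcal B]\le\E[f;\mathcal A]\,\PP(\mathcal B)\qquad\text{for decreasing }f\ge0.
\end{equation}

These inequalities bound probabilities by diagrams, whose edges carry nonnegative functions of the spatial displacement. We always fix the times of the vertices first. Suppose that one vertex of a connected diagram is fixed, and that the positions of the others are summed. Then the diagram is at most the product of the $\ell^1$ norms over any spanning tree and the $\ell^\infty$ norms over the remaining edges.

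A \emph{line of duration $a$} is a function $f\ge0$ on $\Z^d$ with $\|f\|_1\le C$ and, if $a\ge1$, with $\|f\|_\infty\le C\beta a^{-d/2}$. By \eqref{e:k1}, $\tau_a$ is such a line. Translates and reflections of lines are lines. A convolution of a bounded number of lines is a line, and the durations add; to see this, take the $\ell^\infty$ norm of the longest factor. For three lines in parallel we use
\begin{equation}\label{e:three}
\sum_xf_1(x)f_2(x)f_3(x)\le\|f_1\|_\infty\|f_2\|_\infty\|f_3\|_1,
\end{equation}
with the factors in whichever order is convenient.

\subsection{Proof of Lemma \ref{l:pi}}

The lace expansion for oriented percolation is due to Nguyen and Yang \cite{NY93}. We use a variant that expands along the first path, because its diagrams are easy to read off. A similar selection of an earliest path appears in Sakai's expansion for the Ising model \cite{Sakai}.

\emph{Step 1. The expansion.} Let $\gamma$ be a path starting at $o$, and let $s<t$. Let $U_{st}$ be the indicator that there is an \emph{arc} from $\gamma(s)$ to $\gamma(t)$. By this we mean an occupied path between these points which meets $\gamma$ nowhere else, and whose first step precedes the step of $\gamma$ at time $s$. An occupied $\gamma$ is the first path between its endpoints if and only if all $U_{st}$ vanish. Thus
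\[
\tau_n(x)=\sum_{\gamma:\,o\text{ to }(x,n)}\E\bigl[I[\gamma\text{ occupied}]\,\mathcal K[0,n]\bigr],\qquad \mathcal K[a,b]:=\prod_{a\le s<t\le b}(1-U_{st}).
\]

We recall the algebraic identity of Brydges and Spencer \cite{BS}, in the form of \cite[Chapter 3]{Slade}:
\begin{gather*}
\mathcal K[0,n]=\mathcal K[1,n]+\sum_{m=1}^n\mathcal J[0,m]\,\mathcal K[m,n],\\
\mathcal J[0,m]=\sum_{N\ge1}(-1)^N\sum_{\mathcal L}\prod_{st\in\mathcal L}U_{st}\prod_{st\text{ compatible with }\mathcal L}(1-U_{st}).
\end{gather*}
Here $\mathcal L=\{s_1t_1,\dots,s_Nt_N\}$ runs over the \emph{laces} on $[0,m]$. For $N=1$ the only lace is $\{0m\}$. For $N\ge2$,
\[
0=s_1<s_2<t_1\le s_3<t_2\le\dots\le s_N<t_{N-1}<t_N=m.
\]
All we need about compatibility is that $st$ is compatible with $\mathcal L$ when $[s,t]$ is a proper subinterval of some $[s_i,t_i]$.

The factors $\mathcal J[0,m]$ and $\mathcal K[m,n]$ depend on the path and the bonds in their own slabs only. Also $U_{01}=0$. We therefore obtain \eqref{e:ren}, with $J_1=p_cD$ and
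\[
\Pi_m(x)=\sum_{\gamma:\,o\text{ to }(x,m)}\E\bigl[I[\gamma\text{ occupied}]\,\mathcal J[0,m]\bigr]\qquad(m\ge2).
\]
The recursion \eqref{e:ren} determines the $J_m$ from the $\tau_n$, so $\Pi_m$ is symmetric.

\emph{Step 2. The diagrams.} Fix a lace. Cut $\gamma$ at the times $s_i,t_i$ if $N\ge2$, and at time $1$ if $N=1$. This gives at most $2N$ pieces. Among the compatible factors, keep those for which $[s,t]$ lies within one piece. They force each piece to be the first path between its endpoints. So, given the configuration and the positions of the cuts, at most one $\gamma$ contributes.

Choose an arc for each $s_it_i$. Every bond of an arc has an endpoint off $\gamma$, so the arcs share no bond with $\gamma$. Only consecutive arcs overlap in time. Suppose that arcs $i$ and $i+1$ share a bond, and hence a point off $\gamma$. Following arc $i+1$ up to that point and arc $i$ afterwards, we get $U_{s_{i+1}t_i}=1$. This is excluded by a factor that we kept. Thus the pieces and the arcs are all bond-disjoint.

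Apply the BK inequality, and bound the two-point function of each arc by its supremum. This gives
\begin{equation}\label{e:pib}
|\Pi_m(x)|\le\sum_{N\ge1}(C\beta)^N\sum_{\mathcal L}H_{\mathcal L}(x)\prod_{i=1}^N(t_i-s_i)^{-d/2},
\end{equation}
where $H_{\mathcal L}$ is a convolution of at most $2N$ functions $\tau_a$ whose durations add up to $m$.

\emph{Step 3. Extracting two long lines.} One factor of $H_{\mathcal L}$ has duration at least $m/(2N)$. Also, in each term of the convolution, one displacement is at least $|x|/(2N)$. We absorb powers of $N$ into $C^N$. Then \eqref{e:k1} and \eqref{e:k2} give
\begin{equation}\label{e:H}
\begin{aligned}
\|H_{\mathcal L}\|_1&\le C^N,&\qquad \sum_x|x|^2H_{\mathcal L}(x)&\le C^NL^2m,\\
\|H_{\mathcal L}\|_\infty&\le C^N\beta m^{-d/2},& \sum_x|x|^4H_{\mathcal L}(x)&\le C_LC^Nm^2.
\end{aligned}
\end{equation}

The second long line is an arc. For $1\le i<N$, put $a_i=t_i-s_{i+1}\ge1$, and let $a_0=a_N=0$. Write $t_i-s_i=a_{i-1}+b_i+a_i$, so that $b_i\ge0$ and $\sum_i(a_i+b_i)=m$. These numbers determine the lace. Some arc $j$ has duration at least $m/N$, and we bound its factor by $(m/N)^{-d/2}$. For $i<j$, we use arc $i$ to sum over $(b_i,a_i)$. For $i>j$, we use it to sum over $(a_{i-1},b_i)$. The remaining variable $b_j$ is then determined. Since $d>4$, the sum $\sum_{a\ge1,b\ge0}(a+b)^{-d/2}$ is finite, and so
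\begin{equation}\label{e:lace}
\sum_{\mathcal L}\prod_{i=1}^N(t_i-s_i)^{-d/2}\le C^Nm^{-d/2}.
\end{equation}
Insert \eqref{e:H} and \eqref{e:lace} into \eqref{e:pib}. For small $\beta$, the sum over $N$ converges and gives \eqref{e:pi}. \qed

\subsection{Proof of Lemma \ref{l:tail}}

We use dyadic chaining, in the manner of the modulus-of-continuity estimates of Holmes and Perkins \cite{HP}. Let $\nu>0$. A path has a \emph{jump} on a dyadic interval $[i2^k,(i+1)2^k]\subset[0,n]$ if its displacement over this interval exceeds
\[
r_k:=\nu\sqrt n\,(2^k/n)^{1/8}.
\]
Note that $2\sum_{k:2^k\le n}r_k\le25\nu\sqrt n$.

\emph{Proof of \eqref{e:t1}.} Every interval with integer endpoints is a non-overlapping union of dyadic intervals, at most two of each length. So a time interval over which the displacement exceeds $25\nu\sqrt n$ contains a jump. A path that reaches distance more than $q(25\nu\sqrt n+L\sqrt d)$ therefore has $q$ jumps on non-overlapping intervals. By \eqref{e:k2},
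\[
\sum_{k:2^k\le n}\frac n{2^k}\sum_{|y|>r_k}\tau_{2^k}(y)\le C_L\nu^{-4}\sum_{k:2^k\le n}(2^k/n)^{1/2}\le C_L\nu^{-4}.
\]
By independence of slabs, the probability that such a path ends at $(x,n)$, summed over $x$, is at most $C^{q+1}(C_L\nu^{-4})^q$. A large $\nu=\nu(d,L)$ gives \eqref{e:t1}.

\emph{Proof of \eqref{e:t2}.} Let $M_n(h)=\sum_x\tau_n(x)e^{hx_1}$. By \eqref{e:t1}, there is $h_0=h_0(d,L)>0$ such that $M_n(h)\le C_L$ for $0\le h\le h_0/\sqrt n$. Since $M_{a+b}\le M_aM_b$, it follows that $M_n(h)\le C_Le^{C_Lnh^2}$ for all $n$ and $0\le h\le h_0$. For $r\le Ln$, apply Markov's inequality with $h$ a small multiple of $r/n$. As $\tau_n(x)=0$ for $\|x\|_\infty>Ln$, symmetry gives
\begin{equation}\label{e:gt}
\sum_{|x|\ge r}\tau_n(x)\le C_Le^{-c_Lr^2/n}\qquad(r\ge0).
\end{equation}
For $n\ge2$, use $\tau_n\le\tau_{\lfloor n/2\rfloor}*\tau_{\lceil n/2\rceil}$. One of the two displacements is at least $|x|/2$. Sum that factor by \eqref{e:gt}, and bound the other by its supremum. This gives \eqref{e:t2}; the case $n=1$ is trivial.

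\emph{Proof of \eqref{e:t3}.} Take $\nu=\lambda/50$, and consider an occupied path from $o$ to $(x,t)$ with $t\le n$ and $|x|>\lambda\sqrt n$. Put $a_k=\max\{0,2^k(\lfloor t/2^k\rfloor-1)\}$. The intervals $[a_{k+1},a_k]$, $k\ge0$, cover $[0,t-1]$. The $k$th consists of at most two dyadic intervals of length $2^k$, each ending at least $2^k$ steps before $t$. The displacement over $[0,t-1]$ exceeds $\lambda\sqrt n-L\sqrt d\ge25\nu\sqrt n$.

Hence, for some $k$, the path has a jump of length $2^k$ and continues for $2^k$ further steps. By \eqref{e:gt} and \eqref{e:k3}, the probability of this is at most
\[
C_L\sum_{k:2^k\le n}\frac n{2^k}\,\exp\bigl\{-c_L\lambda^2(n/2^k)^{3/4}\bigr\}\,\frac1{2^k}\le\frac{C_L}ne^{-c_L\lambda^2}.
\]
This completes the proof of the lemma. \qed

\section{Proof of Proposition \ref{p:step}}\label{s:step}

In this section $d\in\{5,6\}$, the pair $(m,\varrho)$ is admissible, and $s=Km$. We stress that $C,c,C_L,c_L$ do not depend on $K,m,n$ or $\varrho$.

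\subsection{Framework of the proof}

\subsubsection{Moments along the backbone}

Put $R_j=R(\xi(jm),\xi((j+1)m))$ for $(j+1)m\le n$. Taking $n=m$ in \eqref{e:ad1} gives $\mu_1(m)\le\kappa\varrho m$. Now sum over the positions of $\xi$ at the ends of the slabs concerned, and use independence of slabs and \eqref{e:kappa}. For any $n$ and $i\ne j$, we get
\begin{equation}\label{e:mom}
\begin{gathered}
\|\tau_n\|_1\Q_n[R_j]\le\kappa^3\varrho m,\qquad \|\tau_n\|_1\Q_n[R_j^2]\le9\kappa^2\varrho^2m^2,\\
\|\tau_n\|_1\Q_n[R_iR_j]\le\kappa^5\varrho^2m^2 .
\end{gathered}
\end{equation}

Let $k\le5s$. Under $\Q_k$, cut the backbone into at most $5K$ segments of duration $m$ and a shorter remainder. By \eqref{e:series}, \eqref{e:mom} and \eqref{e:ad2},
\begin{equation}\label{e:adv2}
\mu_2(k)^{1/2}\le\bigl(25\kappa^5K^2+45\kappa^2K\bigr)^{1/2}\varrho m+3\kappa\varrho m\le2\varrho\cdot5s
\end{equation}
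for $K\ge3$. Since $2\le3\times0.97$, this is \eqref{e:ad2} for the new pair. It remains to improve \eqref{e:ad1}.

\subsubsection{Forks}

Let $n$ be a multiple of $5s$, and divide $[0,n]$ into \emph{blocks} $[b,b+5s]$. Each block consists of $5K$ \emph{short slabs} $[jm,(j+1)m]$. Fix a block. Let $Y$ be the sum of $R_j$ over its short slabs, and let $Y'$ be the sum over the short slabs in $[b+s,b+2s]$. Put $R^*=R(\xi(b),\xi(b+5s))$, so that $R^*\le Y$.

Call the block \emph{heavy} if $\Q_n[Y]\ge4.5\varrho s$. In that case \eqref{e:mom} gives
\[
\Q_n[Y']\ge(4.5-4\kappa^3)\varrho s\ge\varrho s/3,\qquad \Q_n[Y'^2]\le10\varrho^2s^2.
\]
By the Schwarz inequality,
\begin{equation}\label{e:E}
\Q_n(\cE)\ge1/360,\qquad\text{where }\cE:=\{Y'\ge\varrho s/6\}.
\end{equation}

We look for a route around the part of the backbone that contributes to $Y'$. Define the time windows
\[
I_1=[b,b+s),\qquad I_2=[b+2s,b+3s),\qquad I_3=[b+4s,b+5s).
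\]
A \emph{fork} with \emph{tip} $z$, where $t_z\in I_3$, is a pair of occupied paths $\gamma_i$ from $\xi(t_i)$ to $z$, with $t_i\in I_i$ $(i=1,2)$, such that $\xi,\gamma_1,\gamma_2$ are pairwise bond-disjoint. Current can travel from $\xi(t_1)$ to $\xi(t_2)$ by going forward along $\gamma_1$ and backward along $\gamma_2$. The next lemma shows that there are enough forks.

\begin{lemma}\label{l:forks}
Let $L$ be sufficiently large, and let $m$ be sufficiently large depending on $d$ and $L$. For every heavy block there is a random set $Z$ of tips of forks such that
\begin{equation}\label{e:Z}
\Q_n[|Z|;\cE]\ge c\beta s^{3-d/2},\qquad \Q_n[|Z|^2]\le Cs^{6-d}\ell(s).
\end{equation}
\end{lemma}

For each tip $z$, select one fork by a fixed rule. Cut $\gamma_1$ and $\gamma_2$ at the multiples of $m$. Cut the part of $\xi$ in the block at the multiples of $m$ and at $t_1,t_2$. We call the resulting subpaths \emph{pieces}; each short slab holds at most four of them. A piece from $u$ to $v$ has resistance $R(u,v)$, flow $\phi_{uv}$ and graph $\cC(u,t_v)$.

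Let $\Sigma(z)$ be the sum of the squared resistances of all the pieces. Call a short slab \emph{crowded} if its closed time interval contains $t_1$, $t_2$ or $t_z$, or if the graphs of two of its pieces share a bond. Let $M(z)$ be the number of crowded short slabs in the block.

\begin{lemma}\label{l:typ}
Let $K^{1/8}\ge2L\sqrt d$. Then, with sums over all tips,
\begin{equation}\label{e:typ}
\Q_n\Bigl[\sum_z\Sigma(z)\Bigr]\le C_LK\varrho^2m^2s^{3-d/2},\qquad
\Q_n\Bigl[\sum_zM(z)\Bigr]\le C_LK^{7/8}s^{3-d/2}.
\end{equation}
\end{lemma}

\subsubsection{Proof of Proposition \ref{p:step}, assuming Lemmas \ref{l:forks} and \ref{l:typ}}

\emph{Step 1. A good fork.} Consider a heavy block. Call a tip \emph{good} if
\[
\Sigma(z)\le\Lambda K\varrho^2m^2\quad\text{and}\quad M(z)\le\Lambda K^{7/8}.
\]
By \eqref{e:typ}, we can choose $\Lambda=\Lambda(d,L)$, independently of $K$, so that the expected number of tips that are not good is at most half the lower bound in \eqref{e:Z}. Apply the Schwarz inequality to the number of good tips in $Z$. This gives
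\begin{equation}\label{e:good}
\Q_n(\cE\text{ occurs and there is a good tip})\ge c_L/\ell(s).
\end{equation}

\emph{Step 2. Diverting current.} Suppose that $\cE$ occurs and that $z$ is a good tip. Put $\theta_j=\phi_{\xi(jm),\xi((j+1)m)}$, and let $\theta$ be the sum of the $\theta_j$ over the block. It is a unit flow from $\xi(b)$ to $\xi(b+5s)$, and $\|\theta\|^2=Y$. For a path made of pieces, let $\Phi$ denote the sum of their flows. Define
\[
\psi=\Phi(\gamma_1)-\Phi(\gamma_2)-\Phi(\xi[t_1,t_2]).
\]
Then $\psi$ has zero divergence, and both $\theta$ and $\psi$ are supported in $\cC(\xi(b),b+5s)$. There are at most $20K$ pieces, so
\begin{equation}\label{e:psi}
\|\psi\|^2\le3\bigl(20K\Sigma(z)\bigr)^{1/2}\le14\sqrt\Lambda\,\varrho s.
\end{equation}

We compute $\langle\theta,\psi\rangle$ slab by slab. If short slab $j$ is not crowded, then $\langle\theta_j,\psi\rangle$ equals $-R_j$ when the slab lies in $[t_1,t_2]$, and equals $0$ otherwise.

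If it is crowded, let $V_j$ be the sum of the resistances of its pieces. Then $R_j\le V_j$ by \eqref{e:series}. At most three pieces of the slab occur in $\psi$, so
\[
|\langle\theta_j,\psi\rangle|\le\tfrac32R_j+\tfrac12V_j\le2V_j,
\]
and hence $\langle\theta_j,\psi\rangle\le-R_j+3V_j$. Since $[b+s,b+2s]\subset[t_1,t_2]$, we conclude that
\[
\langle\theta,\psi\rangle\le-Y'+3\bigl(4M(z)\Sigma(z)\bigr)^{1/2}\le-\bigl(\tfrac16-6\Lambda K^{-1/16}\bigr)\varrho s.
\]

Now fix $K$ so large that the last expression is at most $-\varrho s/12$, and that Lemma \ref{l:typ} applies. By Thomson's principle and \eqref{e:psi},
\[
R^*\le\min_{\eps}\|\theta+\eps\psi\|^2=Y-\frac{\langle\theta,\psi\rangle^2}{\|\psi\|^2}\le Y-c_L\varrho s.
\]
Take $m_0\ge K$ large enough for Lemma \ref{l:forks}. Then $\ell(s)\le2\ell(m)$. Since $R^*\le Y$ always holds, \eqref{e:good} gives
\begin{equation}\label{e:gain}
\Q_n[R^*]\le\Q_n[Y]-c_L\varrho s/\ell(m)\qquad\text{for every heavy block}.
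\end{equation}

\emph{Step 3. Summing over blocks.} The sums of $R^*$ and of $Y$ over all blocks are $S_{5s}$ and $S_m$. If at least half of the blocks are heavy, then \eqref{e:gain} and \eqref{e:ad1} give
\[
\Q_n[S_{5s}]\le\bigl(1-c_L/\ell(m)\bigr)\varrho n.
\]
Otherwise, \eqref{e:mom} and the definition of a heavy block give
\[
\Q_n[S_{5s}]\le\Q_n[S_m]\le\tfrac12(0.9+\kappa^3)\varrho n\le0.97\varrho n.
\]
In both cases \eqref{e:ad1} holds for the new pair, with $\eta=\min\{c_L,0.03\}$. Together with \eqref{e:adv2}, this proves the proposition. \qed

\subsection{Proof of Lemma \ref{l:forks}}

All constants $C,c$ in this proof are independent of $L$. The variables $z,z'$ range over points with times in $I_3$.

\emph{Step 1. Revealing the backbone.} Let $\gamma$ be a path from $o$ to time $n$. A bond out of $\gamma(t)$, $t<n$, is \emph{early} if its step precedes the step of $\gamma$ at time $t$, and \emph{late} if it follows that step. Let $U$ be the set of endpoints, with time at most $n$, of occupied paths that begin with an early bond. Then $\gamma$ is the first path between its endpoints exactly when $\gamma$ is occupied and $U\cap\gamma=\emptyset$.

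Let $U'$ be the set of points $w$ such that $\gamma(jm)\to w$ and $t_w<(j+1)m$, for some $jm\in[b+s,b+2s)$. Reveal the bonds of $\gamma$, its early bonds, and all bonds out of $U\cup U'$. The event that $\gamma$ is a first path and that $U,U'$ are two given sets depends only on the bonds so revealed.

We do this under $\Q_n$ with $\gamma=\xi$. Let $\cF$ be the $\sigma$-field generated by $\xi$ and the revealed bonds, and put $W=\xi\cup U\cup U'$. Then $\cE\in\cF$. Given $\cF$, the unrevealed bonds are independent and have their original probabilities. They include all bonds out of points outside $W$, and all late bonds at times in $I_1\cup I_2$.

\emph{Step 2. Growing two branches.} Let $\omega_1,\omega_2$ be critical configurations, independent of each other and of $\cF$. An \emph{$i$-path} is an $\omega_i$-occupied path that begins with a late bond at a time in $I_i$. Let $A_i$ be the set of endpoints of $i$-paths. Let $A_1^\circ\subset A_1$ be the set of endpoints of those $1$-paths that avoid $W$ after their initial point.

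Complete the revealed configuration as follows. Use $\omega_1$ on the late bonds at times in $I_1$ and on the bonds out of $A_1^\circ$. Use $\omega_2$ on all other unrevealed bonds. Given $\cF$, the set $A_1^\circ$ is found by examining only the bonds on which $\omega_1$ is used. So the completed configuration has law $\Q_n$.

Let $Z$ be the set of $z\in A_1^\circ$ that are endpoints of a $2$-path whose interior points avoid $W\cup A_1^\circ$. For such $z$, both defining paths are occupied in the completed configuration. Looking at the initial points of their bonds shows that they are bond-disjoint from each other and from $\xi$. Thus every $z\in Z$ is a tip. Also $Z\subset A_1\cap A_2$.

Write $\PP'$ for probability conditional on $\cF$. Under $\PP'$, the sets $A_1$ and $A_2$ are independent. Define
\[
g_i(w)=\sum_{t\in I_i}\ \sum_{y:\,(\xi(t),y)\text{ late}}\frac{p_c}{|\Omega|}\,\tau(y,w).
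\]
The term with a given $t$ vanishes unless $t<t_w$. It is then at most $(\tau_1*\tau_{t_w-t-1})(x_w-x_{\xi(t)})$, which is a line of duration $t_w-t$. Consequently,
\begin{equation}\label{e:g}
\sum_{w:\,t_w=t}g_i(w)\le Cs,\qquad g_i(w)\le C\beta s^{1-d/2}\ \text{ if }t_w-t'\ge s\text{ for all }t'\in I_i.
\end{equation}
A union bound, and the tree-graph argument of \cite{AN}, give
\begin{equation}\label{e:tree}
\PP'(w\in A_i)\le g_i(w),\qquad \PP'(w,w'\in A_i)\le g_i(w)g_i(w')+h_i(w,w'),
\end{equation}
where $h_i(w,w')=\sum_yg_i(y)\tau(y,w)\tau(y,w')$. Indeed, $i$-paths to $w$ and $w'$ either share no bond, or have a last common bond, ending at some point $y$.

\emph{Step 3. The main term.} Fix $t_1\in I_1$, $t_2\in I_2$ and a small $\eps_0>0$. By independence of slabs and \eqref{e:kappa}, the $\Q_n$-probability that there are fewer than $\eps_0|\Omega|$ late bonds at time $t_i$ is at most $2(\eps_0+\beta)$. Similarly, by \eqref{e:k1}, the probability that $\xi(t_1)$ and $\xi(t_2)$ are at distance more than $L\sqrt s/\eps_0$ is at most $C\eps_0^2$. Choose $\eps_0=\eps_0(d)$ small and $L$ large. By \eqref{e:E}, with probability at least $1/720$ the event $\cE$ occurs and these three exceptions do not.

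On this event, consider the points $z$ within distance $L\sqrt s$ of $\xi(t_1)$. There are at least $cL^ds^{1+d/2}$ of them. If $y$ is the endpoint of a late bond at time $t_1$ or $t_2$, then $s\le t_z-t_y\le5s$ and $|x_z-x_y|\le CL\sqrt s$. Theorem \ref{t:llt} gives
\[
\tau(y,z)\ge c\beta s^{-d/2}
\]
once $s$ is large depending on $L$. Here $c$ is independent of $L$, because $A\approx1$ and $\sigma^2\approx L^2$. So the pair $(t_1,t_2)$ contributes at least $c\beta s^{1-d/2}$ to $\sum_zg_1(z)g_2(z)$. Summing over the $s^2$ pairs,
\begin{equation}\label{e:main}
\Q_n\Bigl[\sum_zg_1(z)g_2(z);\cE\Bigr]\ge c\beta s^{3-d/2}.
\end{equation}

\emph{Step 4. The corrections.} In passing from \eqref{e:main} to $\Q_n[|Z|;\cE]$ we incur three losses. We show that each is at most $C\beta^2s^{3-d/2}$.

(a) \emph{Overcounting in $g_i$.} By the Bonferroni inequality, $g_i(z)-\PP'(z\in A_i)$ is at most the sum, over pairs of distinct late bonds at times $t'\le t$ in $I_i$, of the probability that both begin $i$-paths to $z$. On that event there are two possibilities. Either $t'<t$ and the earlier path passes through $w=\xi(t)$, or the paths are bond-disjoint until they meet at a point $w$ with $t_w>t$. Use the BK inequality, and bound the line from $\xi(t')$ to $w$ by its supremum. Summing over $z$ with $t_z$ fixed, we get at most
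\[
C\beta\sum_{t\in I_i}\ \sum_{\substack{t'\le t\le t_w\\ t'<t_w}}(t_w-t')^{-d/2}\le C\beta s.
\]
By \eqref{e:g}, it follows that
\[
\sum_z\PP'(z\in A_1\cap A_2)\ge\sum_zg_1(z)g_2(z)-C\beta^2s^{3-d/2}.
\]
A point $z\in A_1\cap A_2$ belongs to $Z$ unless one of the next two cases occurs.

(b) \emph{Some $i$-path to $z$ visits $W$ after its initial point.} The conditional expectation of the number of such $z\in A_1\cap A_2$ is at most
\[
\sum_{w\in W}\sum_zg_i(w)\tau(w,z)g_{3-i}(z)\le C\beta s^{2-d/2}\sum_{w\in W}g_i(w).
\]
Every $w\in W$ is reached from some $\xi(t_0)$ by an occupied path, possibly trivial, that shares no bond with $\xi$. Fix $t_0$, $t_w$, and the time $t<t_w$ in the definition of $g_i$, and average over $\Q_n$. The BK inequality gives a triangle with vertices $\xi(t_0),\xi(t),w$, together with two pendant lines to times $0$ and $n$. The triangle is a closed line of duration at least $|t-t_0|+t_w-t$. Since $d>4$,
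\[
\Q_n\Bigl[\sum_{w\in W}g_i(w)\Bigr]\le C\beta\sum_{t\in I_i}\sum_{t_0}\sum_{t_w>t}(|t-t_0|+t_w-t)^{-d/2}\le C\beta s.
\]
So this loss is at most $C\beta^2s^{3-d/2}$.

(c) \emph{Some $2$-path to $z$ has an interior point $w\in A_1$.} By \eqref{e:tree}, the conditional expectation of the number of such $z\in A_1$ is at most
\[
\sum_{w,z:\,t_w<t_z}\bigl[g_1(w)g_1(z)+h_1(w,z)\bigr]g_2(w)\tau(w,z).
\]
Here $t_w>b+2s$. By \eqref{e:g}, the first term is at most $C(\beta s^{1-d/2})^2s^3\le C\beta^2s^{3-d/2}$.

In the second term, fix $t_1\in I_1$, $t_2\in I_2$, and the times of $w$, $z$ and the branch point $y$. The spatial sum has the form \eqref{e:three} in the variable $x_w-x_y$. The three lines have durations
\[
(t_y-t_1)+(t_w-t_2),\qquad t_w-t_y,\qquad (t_z-t_y)+(t_z-t_w).
\]
The first two add up to at least $s$, and the third is positive. So the spatial sum is at most
\[
C\beta^2s^{-d/2}\bigl((t_z-t_y)+(t_z-t_w)\bigr)^{-d/2}.
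\]
The sum over $t_y,t_w$ converges, and there are $s^3$ choices of $t_1,t_2,t_z$. This again gives $C\beta^2s^{3-d/2}$.

For small $\beta$, the three losses together are at most half of \eqref{e:main}. This proves the first bound in \eqref{e:Z}.

\emph{Step 5. The second moment.} By \eqref{e:tree}, the conditional expectation of $|Z|^2$ is at most
\[
\sum_{z,z'}\ \prod_{i=1,2}\bigl[g_i(z)g_i(z')+h_i(z,z')\bigr].
\]
By \eqref{e:g}, each bracket has sum at most $Cs^4$ over $z,z'$, while $g_i(z)g_i(z')\le Cs^{2-d}$. So all terms other than $h_1h_2$ contribute at most $Cs^{6-d}$.

In the term $h_1h_2$, fix $t_1,t_2,t_z,t_{z'}$ and the times of the two branch points $y_1,y_2$. The spatial sum has the form \eqref{e:three} in the variable $x_{y_2}-x_{y_1}$, with durations
\[
a_0=(t_{y_1}-t_1)+(t_{y_2}-t_2),\qquad a=2t_z-t_{y_1}-t_{y_2},\qquad a'=2t_{z'}-t_{y_1}-t_{y_2}.
\]
Both $a_0+a$ and $a_0+a'$ are at least $s$. Take the supremum of the longer of the last two lines, and then of the longer of the two that remain. This bounds the spatial sum by $Cs^{-d/2}(1+\max\{a,a'\})^{-d/2}$. Moreover,
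\[
\max\{a,a'\}\ge\max\{t_z-t_{y_1},\ t_z-t_{y_2},\ |t_z-t_{z'}|\}.
\]
Summing over the six times gives at most
\[
Cs^{3-d/2}\sum_{r=0}^{5s}(1+r)^{2-d/2}\le Cs^{6-d}\ell(s).
\]
The last inequality is where we use $d\le6$. This proves the second bound in \eqref{e:Z}. \qed

\subsection{Proof of Lemma \ref{l:typ}}

Fix $t_1,t_2,t_z$; there are $s^3$ choices. Put $u_i=\xi(t_i)$. A fork provides bond-disjoint connections
\begin{equation}\label{e:skel}
o\to u_1,\qquad u_1\to u_2,\qquad u_2\to(x,n),\qquad u_1\to z,\qquad u_2\to z.
\end{equation}
The corresponding diagram has one cycle. Each of the two edges into $z$ has duration at least $s$, and deleting either leaves a tree. So if we modify just one of the five edges, we can still extract a factor $Cs^{-d/2}$ from an unmodified edge into $z$, and sum the rest in $\ell^1$. The normalizing factor $\|\tau_n\|_1^{-1}$ of $\Q_n$ is at most $1$.

\emph{The bound on $\Sigma$.} Consider one of the at most $20K$ pieces, and insert its endpoints $u,v$ into the appropriate edge of \eqref{e:skel}. Apply \eqref{e:bk} with $f=R(u,v)^2$, with $\mathcal A=\{u\to v\}$, and with $\mathcal B$ the disjoint occurrence of all the other connections. Then apply the BK inequality to $\mathcal B$. The piece becomes an edge whose $\ell^1$ norm is $\mu_2(t_v-t_u)\le9\varrho^2m^2$. Its contribution is therefore at most $C\varrho^2m^2s^{-d/2}$. Summing over the pieces and the three times gives the first bound in \eqref{e:typ}.

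\emph{The bound on $M$.} Put $\lambda=K^{1/8}$ and $r=\lambda\sqrt m$. At most $CK^{7/8}$ short slabs come within time $s/\lambda$ of $t_1$, $t_2$ or $t_z$. They contribute at most $CK^{7/8}s^{-d/2}$.

Any other short slab is crossed by at most three pieces, each of duration $m$. If it is crowded, then one of the following occurs.
\begin{itemize}
\item[(i)] Two of its pieces start within distance $4r$ of each other.
\item[(ii)] One of its pieces goes further than $r$ from its starting point.
\item[(iii)] An occupied path in the slab starts on a piece, shares no bond with any piece, and has displacement more than $r$.
\end{itemize}
To see this, suppose that none occurs, and follow an occupied path in the slab from the starting point $u$ of a piece. Each excursion from this piece begins within distance $r$ of $u$, and so stays within distance $2r$ of $u$. It cannot reach another piece, because the other pieces stay at distance more than $3r$ from $u$. Thus the graph of each piece lies within distance $2r$ of its starting point, and these graphs are disjoint.

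In case (ii), the BK inequality replaces the piece by $\tau_m^{>r}$. By \eqref{e:t1}, the contribution is at most $C_Le^{-c_L\lambda}s^{-d/2}$.

In case (iii), insert the starting point of the extra path into \eqref{e:skel}. There are at most $3m$ choices of its time and its edge. By the BK inequality and \eqref{e:t3}, the contribution is at most $C_Le^{-c_L\lambda^2}s^{-d/2}$.

In case (i), insert the two starting points into \eqref{e:skel}, and join them by a new edge carrying the function $I[|x|\le4r]$. This function has $\ell^1$ norm at most $Cr^d$. The diagram now has two independent cycles. The edges at $o$ and at $(x,n)$ are bridges. Every other edge that carries a two-point function has duration at least $s/\lambda$. A spanning tree containing the new edge omits two of these edges. The contribution is therefore at most
\[
Cr^d(s/\lambda)^{-d}=C\lambda^{2d}K^{-d/2}s^{-d/2}=CK^{-d/4}s^{-d/2}.
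\]

Each of the three contributions is at most $C_LK^{-1/8}s^{-d/2}$. Summing over the $5K$ short slabs and the three times gives the second bound in \eqref{e:typ}. \qed

\appendix

\section{Random walk estimates: Proof of Corollary \ref{c:rw}}\label{a:rw}

The passage from resistance and volume to the random walk follows a standard route; compare \cite{BJKS}.

The tree-graph inequalities \cite{AN} and \eqref{e:kappa} give $\E[N_kN_n]\le Cn$ and $\E[N_kN_n^2]\le Cn^2$ for $k\le n$. Put $W_n=\sum_{u\in B_n}R(o,u)$. By \eqref{e:dom}, the Schwarz inequality and \eqref{e:mu2},
\begin{equation}\label{e:vol}
\E_\infty|B_n|\le Cn^2,\qquad
\E_\infty[W_n]\le\kappa\sum_{k<n}\mu_2(k)^{1/2}\,\E[N_kN_n^2]^{1/2}\le C_Ln^2\Psi(n).
\end{equation}

Fix the cluster. Its degrees are at most $2|\Omega|$. Let $q_t(u)=P(X_t=u)/\deg u$ and $f=q_{2t}+q_{2t+1}$. Then $\sum_uf(u)\le2$. The graph is bipartite, so $f(o)=q_{2t}(o)$. Let $\nu$ be the spectral measure on $[-1,1]$ with $q_t(o)=\int y^t\,d\nu(y)$. Then
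\[
\sum_{(u,v)\text{ in the IIC}}(f(u)-f(v))^2=\int y^{4t}(1+y)^2(1-y)\,d\nu(y)\le\frac2t\,f(o).
\]
The resistance between $o$ and $u$ in the IIC is at most $R(o,u)$. Hence
\[
f(o)\le f(u)+\bigl(2R(o,u)f(o)/t\bigr)^{1/2}\le f(u)+\tfrac12f(o)+R(o,u)/t.
\]
Averaging over $u\in B_n$ gives
\begin{equation}\label{e:hk}
P(X_{2t}=o)\le\frac{C_L}{|B_n|}\Bigl(1+\frac{W_n}t\Bigr)\qquad(n,t\ge1).
\end{equation}
Also, the expected number of visits to $u$ before $T_n$ is at most $\Reff(n)\deg u$. Therefore
\begin{equation}\label{e:exit}
E[T_n]\le C_L\Reff(n)|B_n|.
\end{equation}

Let $d=5$ and $\eps>0$. Use \eqref{e:k4}, \eqref{e:res}, \eqref{e:vol}, Markov's inequality and the Borel--Cantelli lemma. Almost surely, all sufficiently large powers $n$ of $2$ satisfy
\[
n^{2-\eps}\le|B_n|\le n^{2+\eps},\qquad W_n\le n^{3-\alpha+\eps},\qquad \Reff(n)\le n^{1-\alpha+\eps}.
\]
Given $t$, choose such an $n$ with $n^{3-\alpha}\le t<(2n)^{3-\alpha}$. Then \eqref{e:hk} is at most $C_Ln^{-2+2\eps}$, and letting $\eps\downarrow0$ gives the first inequality in \eqref{e:ds}. The second follows from \eqref{e:exit}, since $T_n$ increases with $n$.

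For $d=6$, take $n=\lceil t^{1/3}(\log t)^{\alpha/3}\rceil+1$, so that $n^2\Psi(n)\le C_Lt$. By \eqref{e:k4} and \eqref{e:vol}, the variables $n^2/|B_n|$ and $W_n/t$ are tight. Part (ii) now follows from \eqref{e:hk}. \qed

\section{The BK inequality with a decreasing weight}\label{a:bk}

\begin{lemma}
Let $\mathcal A,\mathcal B$ be increasing events and let $f\ge0$ be a decreasing function, all depending on finitely many independent bonds. Then \eqref{e:bk} holds.
\end{lemma}

\begin{proof}
We use the bond-splitting argument of van den Berg and Kesten \cite{BK}. Number the bonds $1,\dots,N$, and let $\omega'$ be an independent copy of the configuration $\omega$. A set of bonds is a \emph{witness} for an increasing event if occupying it guarantees the event. Let $H_k$ be the event that there are witnesses $S$ for $\mathcal A$ and $S'$ for $\mathcal B$ such that:
\begin{itemize}
\item all bonds of $S$ are occupied in $\omega$;
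\item the bonds $i\le k$ of $S'$ are occupied in $\omega'$;
\item the bonds $i>k$ of $S'$ are occupied in $\omega$ and do not belong to $S$.
\end{itemize}
Then $H_0=\{\omega\in\mathcal A\circ\mathcal B\}$ and $H_N=\{\omega\in\mathcal A,\ \omega'\in\mathcal B\}$. It suffices to show that
\[
\E[f(\omega);H_{k-1}]\le\E[f(\omega);H_k].
\]

Condition on all variables except $\omega(k)$ and $\omega'(k)$. We may assume that $H_{k-1}$ holds when $\omega(k)=1$, since otherwise it is empty. There are three cases.

If $H_{k-1}$ can be realized with $k\notin S\cup S'$, then both events are certain. If not, but it can be realized with $k\in S$, then $H_{k-1}=\{\omega(k)=1\}\subset H_k$. In the remaining case $k\in S'\setminus S$, so $H_{k-1}=\{\omega(k)=1\}$ and $H_k\supset\{\omega'(k)=1\}$. Because $f$ is decreasing, the conditional expectation of $f(\omega)\omega(k)$ is at most that of $f(\omega)\omega'(k)$. The inequality therefore holds in every case.
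\end{proof}

\end{document}
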